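\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\ad}{ad}

\title{Galois sections conjugate at finitely many places}
\author{Claude}
\date{Autonomous unpublished manuscript}

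\begin{document}
\begin{abstract}
Let $X$ be a projective curve of genus at least four over a number field, with large $\ell$-adic monodromy and with $\ell$-adic Ceresa class of infinite order. We prove that there is a finite set of places such that any two geometrically pro-$\ell$ Galois sections of $X$ which are conjugate at these places are globally conjugate. Consequently $X$ has only finitely many classes of locally geometric pro-$\ell$ sections. For such curves this gives a proof of the Mordell conjecture which uses no heights, no Diophantine approximation and no $p$-adic Hodge theory. These results come from a rigidity theorem for actions on pro-$\ell$ surface groups.
\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}

Fix a prime number $\ell$ and a smooth projective geometrically connected curve $X$ of genus $g\ge 2$ over a number field $K$ with absolute Galois group $G_K$. Denote by $\Delta$ the maximal pro-$\ell$ quotient of $\pi_1(X_{\overline K})$ and by $\Pi$ the corresponding quotient of $\pi_1(X)$. These groups form an exact sequence
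\begin{equation}\label{s1:seq}
1\to \Delta\to \Pi\to G_K\to 1,
\end{equation}
whose continuous sections will be called \textit{pro-$\ell$ sections} of $X$. They are considered up to conjugation by $\Delta$, and each point of $X(K)$ gives one conjugacy class. For the full fundamental group, Grothendieck's section conjecture asserts that there are no other classes, see \cite{stix}. Pro-$\ell$ sections are more numerous. Hoshi showed that they need not come from points and that they can form infinitely many classes \cite{hoshi}.

Two sections are \textit{conjugate at} a finite place $v$ if they become conjugate on a decomposition group $G_v$. A section is \textit{geometric at} $v$ if its restriction to $G_v$ comes from a point of $X(K_v)$, and \textit{locally geometric} if this holds for all finite $v$. We ask how many places are needed to recognize a section. Porowski proved in \cite{por1} that conjugacy on a set of places of density one implies global conjugacy, both for the full fundamental group and for its geometrically pro-solvable quotient. For locally geometric sections of the full group he later showed that it suffices to compare reductions of the local points \cite{por2}, and that one can use sets of strongly positive density, as well as certain infinite sets of density zero \cite{por3}.

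Passing to a \textit{finite} set of places is a problem of a different nature. A rational point has only finitely many possible reductions, so a statement of this kind contains the Mordell conjecture. We prove such a statement for all pro-$\ell$ sections of a sufficiently general curve. Write $\Delta=C^1\supset C^2\supset\cdots$ for the closed lower central series of $\Delta$. The group $H=\Delta/C^2$ is the $\ell$-adic Tate module of the Jacobian $J$ of $X$, with its symplectic form.

\begin{definition}\label{s1:def:general}
The curve $X$ is \textit{$\ell$-general} if $g\ge 4$ and
\begin{enumerate}
\item the image of $G_K$ in $\GL(H)$ contains an open subgroup of $\Symp(H)$,
\item the kernel of $G_K\to\GL(H)$ has infinite image in $\Out(\Delta/C^3)$.
\end{enumerate}
\end{definition}

In the presence of the first condition, the second one says that the $\ell$-adic Ceresa class of $X$ has infinite order \cite{hm}; we will not need this interpretation. In any family of curves of genus $g\ge 4$ which dominates the moduli space, the fibres outside a thin set are $\ell$-general, see Proposition~\ref{s6:prop:generic}.

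\begin{theorem}\label{s1:thm:finite_set}
Suppose that $X$ is $\ell$-general. Then there is a finite set $T$ of finite places of $K$ such that any two pro-$\ell$ sections of $X$ which are conjugate at every $v\in T$ are conjugate. Such a set can be found inside any given set of places of density one.
\end{theorem}

The set $T$ does not depend on the two sections, and the sections are not assumed to be geometric at any place. The places in $T$ will be places of good reduction, and we write $X(\kappa(v))$ for the set of points of the reduced curve over the residue field.

\begin{corollary}\label{s1:cor:finiteness}
Suppose that $X$ is $\ell$-general. Then $T$ can be chosen so that the following hold.
\begin{enumerate}
\item The pro-$\ell$ sections which are geometric at every $v\in T$ form at most $\prod_{v\in T}\#X(\kappa(v))$ conjugacy classes. In particular, there are only finitely many classes of locally geometric pro-$\ell$ sections.
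\item The reduction map $X(K)\to\prod_{v\in T}X(\kappa(v))$ is injective. In particular, $X(K)$ is finite.
\end{enumerate}
\end{corollary}

The finiteness of $X(K)$ is a theorem of Faltings \cite{faltings}, valid for all curves of genus at least two, with other proofs by Vojta \cite{vojta} and by Lawrence and Venkatesh \cite{lv}. We use none of these works, nor the Mordell--Weil theorem. Our global input consists of the theorems of Hermite--Minkowski and Chebotarev. Kim's approach \cite{kim} also relies on nilpotent quotients of $\Delta$, but in general it needs conjectural bounds on Selmer groups, and we need no such bounds. The closest predecessor of part (1) is a theorem of Betts and Stix \cite{bs}. They prove, for every $X$ and for $K$ without CM subfields, that locally geometric sections of the full fundamental group have finite image in each $X(K_v)$. Part (1) bounds the number of global classes, over any number field, and it applies to pro-$\ell$ sections which need not lift to the full group.

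We deduce Theorem~\ref{s1:thm:finite_set} from a statement about groups. Call a closed subgroup of $\Aut(\Delta)$ \textit{rich} if its image in $\GL(H)$ contains an open subgroup of $\Symp(H)$ and if it has an element which acts trivially on $H$ but not on $\Delta/C^3$. Call a profinite group \textit{small} if it has finitely many open subgroups of each index. Two automorphisms of $\Delta$, or two homomorphisms to $\Aut(\Delta)$, are \textit{$\Delta$-conjugate} if they are conjugate by an inner automorphism. All homomorphisms and cocycles are continuous.

\begin{theorem}\label{s1:thm:rigidity}
Let $\Delta$ be the pro-$\ell$ completion of the fundamental group of a closed orientable surface of genus $g\ge4$. Let $G$ be a small profinite group and let $G\to\Out(\Delta)$ be a homomorphism all of whose lifts $G\to\Aut(\Delta)$ have rich image. Then there is an open normal subgroup $N\subset G$ with the following property. If $\rho_1,\rho_2$ are two lifts and every coset of $N$ contains an element $F$ for which $\rho_1(F)$ and $\rho_2(F)$ are $\Delta$-conjugate, then $\rho_1$ and $\rho_2$ are $\Delta$-conjugate.
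\end{theorem}

Here is the plan of the proof. Two lifts differ by a cocycle $c\colon G\to\Delta$. For a suitable filtration of $\Delta$, the leading term of $c$ on a fixed open subgroup is a homomorphism to an $\F_\ell$-vector space, so it is determined by finitely many values. A similar observation underlies the Faltings--Serre method. The difficulty is that local conjugacy gives only $c(F)=\gamma F(\gamma)^{-1}$, with an unknown $\gamma$ for each $F$. We choose $F$ so that it acts almost as an inner automorphism, with leading term $\ad(a)$. Up to an explicit error, the leading term of $c(F)$ then lies in the image of $\ad(a)$. In a surface Lie algebra these images are so far apart, for different $a$, that the leading term of $c$ is forced to be a coboundary. Section~\ref{s:lie} contains the required facts about the Lie algebra and Section~\ref{s:filtration} introduces the filtration. In Section~\ref{s:rich} we find almost inner elements in every rich group. Theorem~\ref{s1:thm:rigidity} is proved in Section~\ref{s:rigidity} and applied to curves in Section~\ref{s:sections}.

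The filtration is of the kind studied by Lazard \cite{lazard}. The fact that inner derivations arise as brackets in degree two is due to Hain, who used it to study sections of the universal curve \cite{hain}. Theorem~\ref{s1:thm:rigidity} may also be compared with Grossman's theorem that a pointwise inner automorphism of a surface group is inner \cite{grossman}.

Our results fall short of the section conjecture, as we do not show that the finitely many classes in Corollary~\ref{s1:cor:finiteness} come from points. We also do not prove Theorem~\ref{s1:thm:finite_set} for the full fundamental group, or for all curves. Theorem~\ref{s6:thm:pointed} describes what remains without the second condition of Definition~\ref{s1:def:general}. It would be interesting to treat the sections left out there, such as those of Weierstrass points on hyperelliptic curves.

\section{Surface Lie algebra}\label{s:lie}

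From now on $g\ge4$. For a commutative ring $k$, let $L(k)$ be the quotient of the free Lie algebra over $k$ on $x_1,y_1,\ldots,x_g,y_g$ by the ideal generated by $\omega=\sum_i[x_i,y_i]$. It is graded by the \textit{length} of brackets, and $L_m(k)$ is the part of length $m$. Put $L=L(\F_\ell)$ and
\[
a_i=[x_4,x_i]\quad(i=1,2,3),\qquad P=\F_\ell a_1\oplus\F_\ell a_2\oplus\F_\ell a_3\subset L_2.
\]
The subalgebra generated by two elements $a,b$ is denoted by $L\langle a,b\rangle$.

\begin{lemma}\label{s2:lem:free}
Let $I\subset L$ be the ideal generated by the generators other than $x_4$, so that $L=\F_\ell x_4\oplus I$. Then $I$ is the free Lie algebra on the elements
\[
y_4,\qquad \ad(x_4)^mx_i,\qquad \ad(x_4)^my_i\qquad(m\ge0,\ i\ne4).
\]
\end{lemma}
\begin{proof}
By the elimination theorem \cite[Ch.~II, \S2.9]{bourbaki}, the corresponding ideal $\tilde I$ of the free Lie algebra is free on the elements $\ad(x_4)^me$, where $m\ge0$ and $e\neq x_4$ is a generator. The kernel of $\tilde I\to I$ is the ideal of $\tilde I$ generated by the elements
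\[
\ad(x_4)^m\omega=\ad(x_4)^{m+1}y_4+\sum_{i\ne4}\ad(x_4)^m[x_i,y_i],\qquad m\ge0.
\]
The sum on the right involves only free generators with $e\ne y_4$. Hence these relations simply eliminate the generators $\ad(x_4)^{m+1}y_4$.
\end{proof}

\begin{lemma}\label{s2:lem:brackets}
The following statements hold in $L$.
\begin{enumerate}
\item If $a,b\in P$ are linearly independent and $[a,u]=[b,v]$, then $u,v\in L\langle a,b\rangle$.
\item The centralizer of a nonzero element $a\in P$ is $\F_\ell a$.
\item We have $[a_1,L]\cap[a_2,L]\cap[a_3,L]=0$.
\item Suppose that $z_i\in[a_i,L]$ for $i=1,2,3$ and that $z_i+z_k\in[a_i+a_k,L]$ for $i<k$. Then there is $u\in L$ with $z_i=[a_i,u]$ for $i=1,2,3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{s2:lem:free}, the elements $[a,x_4]$ and $[b,x_4]$ are linearly independent modulo $[I,I]$. Reducing the equation modulo $[I,I]$ we obtain $u,v\in I$. The same lemma shows that $a,b$ belong to a free generating set of $I$. Embed $I$ in the free associative algebra on this set, and let $r$ be the endomorphism which fixes $a,b$ and kills all other letters. Then $r(I)=L\langle a,b\rangle$. The elements $u'=u-r(u)$ and $v'=v-r(v)$ satisfy
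\[
au'-bv'=u'a-v'b,
\]
and each word occurring in them contains a letter different from $a,b$. Define the head of such a word to be its longest initial segment in the letters $a,b$. Suppose that $(u',v')\ne(0,0)$. Let $m$ be the largest number of letters in a head occurring in $u'$ or $v'$, and let $u'_m,v'_m$ be the parts with heads of $m$ letters. On the right side of the equation all heads have at most $m$ letters. On the left side, the part with heads of $m+1$ letters is $au'_m-bv'_m\ne0$. This contradiction shows that $u=r(u)$ and $v=r(v)$.

(2) Complete $a$ to a basis $a,b,b'$ of $P$. If $[a,u]=0$, then (1) with $v=0$ gives $u\in L\langle a,b\rangle\cap L\langle a,b'\rangle$. This intersection is $\F_\ell a$, because $a,b,b'$ are free generators.

(3) If $[a_1,u_1]=[a_2,u_2]=[a_3,u_3]$, then $u_1\in L\langle a_1,a_2\rangle\cap L\langle a_1,a_3\rangle=\F_\ell a_1$ by (1). Thus $[a_1,u_1]=0$.

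(4) Write $z_i=[a_i,u_i]$ and $z_i+z_k=[a_i+a_k,u_{ik}]$. Then $[a_i,u_i-u_{ik}]=[a_k,u_{ik}-u_k]$, hence $u_i-u_k\in L\langle a_i,a_k\rangle$ by (1). Consider the equality
\[
(u_1-u_2)+(u_2-u_3)=u_1-u_3
\]
in the free Lie algebra on $a_1,a_2,a_3$. A multihomogeneous component involving two letters can occur in only one of the three differences, so it vanishes. Therefore $u_i-u_k\in\F_\ell a_i+\F_\ell a_k$. The same equality now gives scalars $\lambda_i$ with $u_i-u_k=\lambda_ia_i-\lambda_ka_k$. The element $u=u_i-\lambda_ia_i$ is independent of $i$ and has the required property.
\end{proof}

We will also use the two elements $E_1,E_2$ of $\mathfrak{sp}_{2g}(\Z)$ given by
\[
E_1(x_4)=y_4,\quad E_1(y_4)=0,\qquad E_2(x_4)=x_4,\quad E_2(y_4)=-y_4,
\]
and equal to zero on the other generators. They act on $L$ as derivations which preserve length. Put $\fe=\F_\ell E_1\oplus\F_\ell E_2$.

\begin{lemma}\label{s2:lem:independence}
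For $0\ne a\in P$ the elements $E_1(a)$ and $E_2(a)$ are linearly independent. Moreover, $\fe(a_1)\cap\fe(a_2)=0$.
\end{lemma}
\begin{proof}
The six elements $E_1(a_i)=[y_4,x_i]$ and $E_2(a_i)=[x_4,x_i]$ are linearly independent in $L_2=(\bigwedge^2L_1)/\F_\ell\omega$.
\end{proof}

Both lemmas will be applied to polynomials with coefficients in $L$, one coefficient at a time.

\section{Weighted filtration}\label{s:filtration}

Let $\Delta$ be a pro-$\ell$ surface group of genus $g$, with generators $\xi_i,\eta_i$ and the relation $\prod_i[\xi_i,\eta_i]=1$. By Labute's theorem \cite{labute}, the Lie algebra $\bigoplus_mC^m/C^{m+1}$ is $L(\Z_\ell)$, with $\xi_i,\eta_i$ corresponding to $x_i,y_i$, and each $L_m(\Z_\ell)$ is a free $\Z_\ell$-module. Let $R=\Z_\ell[[\Delta]]$ and let $\mathcal J$ be its augmentation ideal. The enveloping algebra of $L(\Z_\ell)$ maps onto $\bigoplus_m\mathcal J^m/\mathcal J^{m+1}$. This map is an isomorphism, since it is one over $\Q_\ell$ by \cite{quillen} and its source is torsion-free.

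Fix an integer $w\ge2$, which will be chosen large later, and define
\[
R_n=\sum_{mw+j\ge n}\ell^j\mathcal J^m,\qquad\Delta_n=\Delta\cap(1+R_n).
\]
The $\Delta_n$ are open characteristic subgroups with trivial intersection. We have $\Delta_w=\Delta$ and $C^m\subset\Delta_{mw}$. If $\delta\in\Delta_n\setminus\Delta_{n+1}$, then the class of $\delta$ in $\Delta_n/\Delta_{n+1}$ is called its \textit{symbol} and is denoted by $\sigma(\delta)$. We grade the Lie algebra $L[\pi]=L\otimes\F_\ell[\pi]$ by giving $\pi^jL_m$ the \textit{degree} $mw+j$. It is also graded by length, with $\pi$ of length zero.

\begin{lemma}\label{s3:lem:graded}
There is an isomorphism of graded Lie rings $\bigoplus_n\Delta_n/\Delta_{n+1}\cong L[\pi]$ with the following properties. If $\delta\in C^m$ has nonzero image in $L_m$, then this image is $\sigma(\delta)$. For every $\delta\ne1$ we have $\sigma(\delta^\ell)=\pi\sigma(\delta)$, and conjugate elements have the same symbol.
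\end{lemma}
\begin{proof}
Choose $\Z_\ell$-linear splittings of the $\mathcal J$-adic filtration, so that $R=\prod_mV_m$ with $V_m\cong\mathcal J^m/\mathcal J^{m+1}$. Then $R_n=\prod_m\ell^{\max(0,n-mw)}V_m$. Consequently $\bigoplus_nR_n/R_{n+1}=U[\pi]$, where $U$ is the enveloping algebra of $L$ and $\pi$ is the class of $\ell$. The map $\delta\mapsto\delta-1$ embeds $\Delta_n/\Delta_{n+1}$ in $R_n/R_{n+1}$. It is invariant under conjugation and it takes commutators to brackets. For $\delta\in\Delta_n$ with $n\ge2$ the binomial formula gives
\[
\delta^\ell-1\equiv\ell(\delta-1)\pmod{R_{n+2}}.
\]
This proves the stated properties and shows that the image contains $L[\pi]$.

For the opposite inclusion, choose elements $e_\nu\in\Delta$ which lift bases of all the modules $C^m/C^{m+1}$. Each element of $\Delta$ is an ordered convergent product $\prod_\nu e_\nu^{\lambda_\nu}$ with $\lambda_\nu\in\Z_\ell$. The symbols of the nontrivial factors lie in $L[\pi]$ and are linearly independent. Hence the symbol of the product is the sum of those of smallest degree.
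\end{proof}

In particular $\Delta$ has trivial centre, by Lemma~\ref{s2:lem:brackets}(2). For $d\ge1$ let $A_d$ be the kernel of $\Aut(\Delta)\to\Aut(\Delta/\Delta_{w+d})$, which is an open normal subgroup.

\begin{lemma}\label{s3:lem:derivations}
For $\alpha\in A_d$ and $\delta\in\Delta_n$ we have $\alpha(\delta)\delta^{-1}\in\Delta_{n+d}$, and the map $\delta\mapsto\alpha(\delta)\delta^{-1}$ induces an $\F_\ell[\pi]$-linear derivation $D_d(\alpha)$ of $L[\pi]$ of degree $d$. Moreover:
\begin{enumerate}
\item the map $D_d$ is a homomorphism with kernel $A_{d+1}$,
\item if $d\ge2$, then $\alpha^\ell\in A_{d+1}$ and $D_{d+1}(\alpha^\ell)=\pi D_d(\alpha)$,
\item if $\beta\in\Delta_d\setminus\Delta_{d+1}$, then $\Inn(\beta)\in A_d$ and $D_d(\Inn(\beta))=\ad(\sigma(\beta))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the $\Z_\ell$-linear operator $\partial=\alpha-1$ on $R$. It satisfies $\partial(rr')=\partial(r)\alpha(r')+r\partial(r')$. For each generator $e$ of $\Delta$ we have $\partial(e-1)\in R_{w+d}$. The ideal $\mathcal J^m$ is topologically spanned by products of at least $m$ elements of the form $e-1$, so $\partial(R_n)\subset R_{n+d}$ for all $n$. Thus $\partial$ induces a derivation of $U[\pi]$ of degree $d$. The identity $\alpha(\delta)\delta^{-1}-1=\partial(\delta-1)\delta^{-1}$ shows that it preserves $L[\pi]$ and has the stated description. Statements (1) and (3) are immediate. Statement (2) follows by expanding $(1+\partial)^\ell$, as $2d\ge d+2$.
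\end{proof}

The next lemma describes the coboundaries of an almost inner automorphism. What matters is that it holds for all $\gamma$, however deep in the filtration.

\begin{lemma}\label{s3:lem:coboundaries}
Let $b\in\Delta$ have symbol $a\in P\setminus\{0\}$, let $j\ge0$ and put $d=2w+j$. Let $\psi\in A_{d+1}$ satisfy $D_{d+1}(\psi)=\pi^{d+1}E$ with $0\ne E\in\fe$, and put $\alpha=\Inn(b^{\ell^j})\circ\psi$. Then for every $\gamma\ne1$ in $\Delta$ the element $\gamma\alpha(\gamma)^{-1}$ is nontrivial, and
\[
\sigma\bigl(\gamma\alpha(\gamma)^{-1}\bigr)\in\pi^j\bigl[a,L[\pi]\bigr]\oplus\F_\ell[\pi]\,E(a).
\]
\end{lemma}
\begin{proof}
We can write $\gamma=\gamma'b^\lambda$ with $\lambda\in\Z_\ell$, where either $\gamma'=1$ or $\sigma(\gamma')\notin\F_\ell[\pi]a$. Indeed, if the symbol of an element is a scalar multiple of $\pi^ia$, then multiplying it by a power of $b^{\ell^i}$ moves it deeper in the filtration. This procedure either stops or converges. Now
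\[
\gamma\alpha(\gamma)^{-1}=(\gamma'z\gamma'^{-1})\,z',\qquad z=b^\lambda\alpha(b^\lambda)^{-1},\qquad z'=\gamma'\alpha(\gamma')^{-1}.
\]
The element $z$ is the conjugate of $b^\lambda\psi(b^\lambda)^{-1}$ by $b^{\ell^j}$. If $\lambda\ne0$, its symbol is therefore $-\pi^{d+1}E(\sigma(b^\lambda))$, which is a nonzero element of $\F_\ell[\pi]E(a)$ by Lemma~\ref{s2:lem:independence}. Next, $D_d(\alpha)=\pi^j\ad(a)$. If $\gamma'\ne1$, the symbol of $z'$ is therefore $-\pi^j[a,\sigma(\gamma')]$, which is nonzero by Lemma~\ref{s2:lem:brackets}(2).

The first of these symbols has length two, while all components of the second have length at least three. So they cannot cancel, and the symbol of the product is one of them or their sum.
\end{proof}

\section{Rich groups of automorphisms}\label{s:rich}

In this section $\Gamma\subset\Aut(\Delta)$ is a rich subgroup. We show that it contains automorphisms of the form considered in Lemma~\ref{s3:lem:coboundaries}.

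Recall the Johnson homomorphisms. Let $\Gamma^m$ be the subgroup of $\Gamma$ acting trivially on $\Delta/C^{m+1}$. For $\alpha\in\Gamma^m$, the map $\delta\mapsto\alpha(\delta)\delta^{-1}$ induces a derivation $\tau_m(\alpha)$ of $L(\Z_\ell)$ which raises length by $m$. Each $\tau_m$ is a $\Gamma$-equivariant homomorphism with kernel $\Gamma^{m+1}$, and these maps take commutators to brackets. Let $\fn_m$ be the $\Q_\ell$-span of $\tau_m(\Gamma^m)$ and put $V=H\otimes\Q_\ell$. As $\Gamma$ is rich, each $\fn_m$ is stable under the algebraic group $\Symp(V)$, and $\fn_1\ne0$. We also have $[\fn_1,\fn_1]\subset\fn_2$.

The following lemma is a form of the observation of Hain \cite{hain} mentioned in the introduction. We give a direct proof.

\begin{lemma}\label{s4:lem:inner}
The space $\fn_2$ contains $\ad(u)$ for every $u\in L_2(\Q_\ell)$.
\end{lemma}
\begin{proof}
Normalize the symplectic form by $\langle x_i,y_i\rangle=1$. There is an equivariant linear map $t\mapsto\theta_t$ from $\bigwedge^3V$ to the derivations of $L(\Q_\ell)$ raising length by one, given on $z\in V$ by
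\[
\theta_{u_1\wedge u_2\wedge u_3}(z)=\langle z,u_1\rangle[u_2,u_3]+\langle z,u_2\rangle[u_3,u_1]+\langle z,u_3\rangle[u_1,u_2].
\]
This formula kills $\omega$ by the Jacobi identity. Viewing $\omega$ as an element of $\bigwedge^2V$, we have $\theta_{u\wedge\omega}=\ad(u)$ for $u\in V$.

This map is surjective. Indeed, lift a derivation to a derivation $\theta$ of the free Lie algebra. Then $\theta(\omega)=[u,\omega]$ for some $u\in V$, and after subtracting $\ad(u)$ we may assume that $\theta(\omega)=0$. This means that $\sum_i\bigl(\theta(x_i)\otimes y_i-\theta(y_i)\otimes x_i\bigr)$ lies in the kernel of the bracket map on $\bigwedge^2V\otimes V$. That kernel is spanned by the Jacobi relations, and they correspond to the derivations $\theta_{u_1\wedge u_2\wedge u_3}$.

The representation $\bigwedge^3V$ is the sum of two nonisomorphic irreducible representations, namely $V\wedge\omega$ and the kernel $W$ of the contraction $\bigwedge^3V\to V$. The preimage of $\fn_1$ is nonzero, so it contains one of them. If it contains $V\wedge\omega$, then $\fn_2$ contains $[\ad(x_1),\ad(x_3)]=\ad([x_1,x_3])$.

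Suppose that it contains $W$. Put $t=x_1\wedge x_2\wedge y_2$ and $t'=x_3\wedge x_4\wedge y_4$. Then $(g-1)t-x_1\wedge\omega$ and $(g-1)t'-x_3\wedge\omega$ belong to $W$. The derivation $\theta_t$ kills all generators except $y_1,x_2,y_2$, and its values on generators involve only $x_1,x_2,y_2$. The same holds for $\theta_{t'}$ with the indices $3,4$ in place of $1,2$. Hence $[\theta_t,\theta_{t'}]=0$ and $\theta_t(x_3)=\theta_{t'}(x_1)=0$. It follows that $\fn_2$ contains
\[
\bigl[(g-1)\theta_t-\ad(x_1),\,(g-1)\theta_{t'}-\ad(x_3)\bigr]=\ad([x_1,x_3]).
\]

In both cases the elements $u\in L_2(\Q_\ell)$ with $\ad(u)\in\fn_2$ form a nonzero subrepresentation. Since $L_2(\Q_\ell)$ is irreducible, the lemma follows.
\end{proof}

Put $b_i=[\xi_4,\xi_i]$ for $i=1,2,3$. For every choice of $w$ we have $\sigma(b_i)=a_i$, and $\sigma(b_ib_k)=a_i+a_k$ for $i\ne k$.

\begin{proposition}\label{s4:prop:elements}
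There are integers $w\ge2$ and $j\ge0$ and elements $\alpha_1,\alpha_2,\alpha_3,\psi_1,\psi_2$ of $\Gamma$ such that, for the filtration defined by $w$ and for $d=2w+j$, we have:
\begin{enumerate}
\item $\alpha_i\in\Inn(b_i^{\ell^j})A_{d+2}$ for all $i$, and $\alpha_i\alpha_k\in\Inn((b_ib_k)^{\ell^j})A_{d+2}$ for $i<k$,
\item $\psi_r\in A_{d+1}$ and $D_{d+1}(\psi_r)=\pi^{d+1}E_r$ for $r=1,2$.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $\tau_2(\Gamma^2)$ is compact, hence a $\Z_\ell$-lattice in $\fn_2$. By Lemma~\ref{s4:lem:inner} there are $j\ge0$ and $\alpha_i\in\Gamma^2$ with $\tau_2(\alpha_i)=\ell^j\ad([x_4,x_i])$. Choose also $m\ge2$ and $\psi'_1,\psi'_2\in\Gamma$ such that $\psi'_r$ acts on $H$ by $\exp(\ell^mE_r)$, which is congruent to $1+\ell^mE_r$ modulo $\ell^{m+1}$. Only now do we choose $w$, requiring that $w\ge j+2$ and $w\ge m+1$.

The automorphisms $\alpha_i$ and $\Inn(b_i^{\ell^j})$ agree on $\Delta/C^4$, and so do $\alpha_i\alpha_k$ and $\Inn((b_ib_k)^{\ell^j})$. Since $C^4\subset\Delta_{4w}\subset\Delta_{w+d+2}$, this proves (1).

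Let $e$ be one of the generators of $\Delta$. Then $\psi'_r(e)e^{-1}=h^{\ell^m}h'$, where $h\in\Delta$ has image $E_r(\sigma(e))$ in $L_1$ and $h'\in C^2\subset\Delta_{w+m+1}$. Thus $\psi'_r\in A_m$ and $D_m(\psi'_r)=\pi^mE_r$. By Lemma~\ref{s3:lem:derivations}(2), the $\ell^{d+1-m}$-th power $\psi_r$ of $\psi'_r$ satisfies (2).
\end{proof}

\section{Rigidity of lifts}\label{s:rigidity}

Let $G$ be a small profinite group. We first prove Theorem~\ref{s1:thm:rigidity} when one of the two lifts is close to a given one.

\begin{proposition}\label{s5:prop:rigidity}
Let $\rho\colon G\to\Aut(\Delta)$ have rich image. Then there are open normal subgroups $N\subset G$ and $A\subset\Aut(\Delta)$ with the following property. Let $\rho_1,\rho_2\colon G\to\Aut(\Delta)$ induce the same outer action, and suppose that $\rho_1\equiv\rho$ modulo $A$. If every coset of $N$ contains an element $F$ for which $\rho_1(F)$ and $\rho_2(F)$ are $\Delta$-conjugate, then $\rho_1$ and $\rho_2$ are $\Delta$-conjugate.
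\end{proposition}
\begin{proof}
Apply Proposition~\ref{s4:prop:elements} to $\Gamma=\rho(G)$, and choose $f_i,\varphi_r\in G$ with $\rho(f_i)=\alpha_i$ and $\rho(\varphi_r)=\psi_r$. Put $A=A_{d+2}$ and define open subgroups $G_2\subset G_1\subset G_0$ of $G$ by
\begin{align*}
G_2&=\rho^{-1}(A),\\
G_1&=\{h\in\rho^{-1}(A_{d+1}) : D_{d+1}(\rho(h))\in\pi^{d+1}\fe\},\\
G_0&=\langle G_1,f_1,f_2,f_3\rangle.
\end{align*}
For $h\in G_1$ write $D_{d+1}(\rho(h))=\pi^{d+1}E_h$. Then $h\mapsto E_h$ is a surjective homomorphism $G_1\to\fe$. As $G$ is small, there are only finitely many homomorphisms $G_0\to\F_\ell$. Let $N$ be an open normal subgroup of $G$ contained in $G_2$ and in the kernels of all of them.

Let $\rho_1,\rho_2$ be as in the statement, and let $G$ act on $\Delta$ through $\rho_1$. Since $\rho_1\equiv\rho$ modulo $A$, the elements $\rho_1(f_i)$ also satisfy Proposition~\ref{s4:prop:elements}(1), and $\rho_1$ defines the same groups $G_i$ and the same $E_h$. In particular $\rho_1(G_0)\subset A_d$. Write $\rho_2(f)=\Inn(c(f))\rho_1(f)$. As $\Delta$ has trivial centre, this defines a cocycle $c\colon G\to\Delta$. Conjugating $\rho_2$ by $\delta\in\Delta$ replaces $c$ with
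\[
c^\delta(f)=\delta\,c(f)\,f(\delta)^{-1}.
\]
The hypothesis says that each coset of $N$ contains an element $F$ with $c(F)=\gamma F(\gamma)^{-1}$ for some $\gamma\in\Delta$. It is preserved when $c$ is replaced with $c^\delta$.

We claim that if $n\ge w$ and $c(G_0)\subset\Delta_n$, then $c^\delta(G_0)\subset\Delta_{n+1}$ for some $\delta\in\Delta_{\max(w,n-d)}$. The group $G_0$ acts trivially on the $\F_\ell$-vector space $\Delta_n/\Delta_{n+1}$. Hence $c$ induces a homomorphism
\[
\bar c\colon G_0\to\Delta_n/\Delta_{n+1}\subset L[\pi],
\]
which vanishes on $N$. Let $(f,a)$ be one of the six pairs $(f_i,a_i)$ and $(f_if_k,a_i+a_k)$ with $i<k$, and let $h\in G_1$ satisfy $E_h\ne0$. Choose $F\in fhN$ as in the hypothesis. Then $\bar c(F)=\bar c(fh)$, and $\rho_1(F)$ is an automorphism of the form considered in Lemma~\ref{s3:lem:coboundaries}, with $E=E_h$. The element $\bar c(F)$ is either zero or the symbol of $c(F)$. Therefore
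\begin{equation}\label{s5:eq:local}
\bar c(f)+\bar c(h)\in\pi^j\bigl[a,L[\pi]\bigr]\oplus\F_\ell[\pi]\,E_h(a).
\end{equation}
Recall that the first summand lies in lengths at least three and the second in length two.

Let $h'\in G_1$ be arbitrary. Since $\fe$ has more than two elements, there is $h\in G_1$ with $E_h\ne0$ and $E_{hh'}\ne0$. Subtracting \eqref{s5:eq:local} for $h$ from \eqref{s5:eq:local} for $hh'$ we get
\[
\bar c(h')\in\bigl[a_i,L[\pi]\bigr]\oplus\F_\ell[\pi]\,\fe(a_i),\qquad i=1,2,3.
\]
By Lemma~\ref{s2:lem:brackets}(3) and Lemma~\ref{s2:lem:independence} these three spaces have zero intersection. Thus $\bar c(G_1)=0$.

Now apply \eqref{s5:eq:local} with $h=\varphi_1$ and with $h=\varphi_2$. The part of $\bar c(f)$ of length two lies in $\F_\ell[\pi]E_1(a)\cap\F_\ell[\pi]E_2(a)$, which is zero by Lemma~\ref{s2:lem:independence}. So $\bar c(f)\in\pi^j[a,L[\pi]]$ for all six pairs. Lemma~\ref{s2:lem:brackets}(4), applied to the elements $\pi^{-j}\bar c(f_i)$, gives $u\in L[\pi]$ with
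\[
\bar c(f_i)=\pi^j[a_i,u],\qquad i=1,2,3.
\]
We may take $u$ homogeneous of degree $n-d$. Let $\delta$ have symbol $u$, or let $\delta=1$ if $u=0$. For $f\in G_0$, the element
\[
c^\delta(f)=\bigl(\delta c(f)\delta^{-1}\bigr)\bigl(\delta f(\delta)^{-1}\bigr)
\]
lies in $\Delta_n$ and has class $\bar c(f)-D_d(\rho_1(f))(u)$. This class is additive in $f$. It vanishes for $f=f_i$ by the choice of $u$, and for $f\in G_1$ because both terms vanish. So it vanishes on $G_0$, which proves the claim.

Apply the claim repeatedly, starting from $n=w$. The elements $\delta$ tend to the identity, so their product converges. After conjugating $\rho_2$ by this product we may assume that $c(G_0)=1$.

It remains to show that $c(f)=1$ for every $f\in G$. The subgroup $G_2$ is normal in $G$ and $c$ is trivial on it. Hence for $h\in G_2$ we have
\[
h(c(f))=c(hf)=c(f\cdot f^{-1}hf)=c(f).
\]
Take $h=f_i^{\ell^2}$. By Lemma~\ref{s3:lem:derivations}(2) this element lies in $G_2$, and $D_{d+2}(\rho_1(h))=\pi^{j+2}\ad(a_i)$. If $c(f)\ne1$, its symbol therefore commutes with $a_1$ and $a_2$. This contradicts Lemma~\ref{s2:lem:brackets}(2).
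\end{proof}

\begin{proof}[Proof of Theorem~\ref{s1:thm:rigidity}]
We may assume that a lift exists. Choosing one identifies the set of all lifts with the set of cocycles
\[
Z^1(G,\Delta)=\varprojlim Z^1(G,\Delta/\Delta'),
\]
where $\Delta'$ runs through the open characteristic subgroups of $\Delta$. A cocycle with values in $\Delta/\Delta'$ is determined by a homomorphism from $G$ to the finite group $(\Delta/\Delta')\rtimes\Aut(\Delta/\Delta')$. Since $G$ is small, each set in the inverse limit is finite, so the set of lifts is compact.

For each lift $\rho$, let $N_\rho$ and $A_\rho$ be given by Proposition~\ref{s5:prop:rigidity}. The lifts congruent to $\rho$ modulo $A_\rho$ form an open neighbourhood of $\rho$. Finitely many of these neighbourhoods cover all lifts, and we let $N$ be the intersection of the corresponding groups $N_\rho$.
\end{proof}

\section{Sections over number fields}\label{s:sections}

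We return to the curve $X$ and to sequence~\eqref{s1:seq}. Since $\Delta$ has trivial centre, we have $\Pi=\Aut(\Delta)\times_{\Out(\Delta)}G_K$. Thus a pro-$\ell$ section $s$ is the same as a lift $\rho_s\colon G_K\to\Aut(\Delta)$ of the outer Galois action, and this correspondence respects global and local conjugacy.

Let $S$ be a finite set of places containing the infinite places, the places dividing $2\ell$, the places ramified over $\Q$ and the places of bad reduction of $X$. Write $G_{K,S}$ for the Galois group of the maximal extension of $K$ unramified outside $S$. This group is small by the Hermite--Minkowski theorem.

For $v\notin S$, specialization identifies $\Delta$ with the geometric pro-$\ell$ fundamental group of the special fibre \cite[Exp.~X]{sga1}. This has two consequences. First, the outer action factors through $G_{K,S}$. Second, the conjugacy class of the local pro-$\ell$ section of a point of $X(K_v)$ depends only on its image in $X(\kappa(v))$. The next lemma is a standard weight argument, compare \cite{hoshi,stix}.

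\begin{lemma}\label{s6:lem:unramified}
For every pro-$\ell$ section $s$ the homomorphism $\rho_s$ factors through $G_{K,S}$.
\end{lemma}
\begin{proof}
Let $v\notin S$, let $q=\#\kappa(v)$ and let $F\in G_v$ lift the Frobenius. The image of the inertia group lies in the pro-$\ell$ group $\Inn(\Delta)\cong\Delta$. So it is topologically generated by an element $\delta$ with $\rho_s(F)(\delta)=\delta^q$. Suppose that $\delta\ne1$. Choose an open characteristic subgroup $\Delta'$ not containing $\delta$ and put $B=\Delta'\langle\delta\rangle$. Then $\rho_s(F)$ preserves $B$, and $\delta$ has nonzero image in the torsion-free group $B^{ab}$. Hence $q$ is an eigenvalue of $\rho_s(F)$ on $B^{ab}$.

On the other hand, $\rho_s(F)$ is conjugation by a lift of the Frobenius to the geometrically pro-$\ell$ fundamental group of the special fibre. This lift and $B$ topologically generate an open subgroup, which defines a smooth projective geometrically connected curve over $\kappa(v)$. The Tate module of its Jacobian is $B^{ab}$. By Weil's theorem all eigenvalues have absolute value $q^{1/2}$, a contradiction.
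\end{proof}

\begin{proof}[Proof of Theorem~\ref{s1:thm:finite_set}]
As $X$ is $\ell$-general, every lift of the outer action has rich image. Apply Theorem~\ref{s1:thm:rigidity} to $G=G_{K,S}$, and let $M/K$ be the finite Galois extension fixed by $N$. By Chebotarev's theorem, any set of places of density one contains a finite set $T$, disjoint from $S$, such that every conjugacy class of $\Gal(M/K)$ is the Frobenius class of some $v\in T$.

Let $s$ and $t$ be conjugate at all $v\in T$. By Lemma~\ref{s6:lem:unramified} we may regard $\rho_s$ and $\rho_t$ as homomorphisms on $G$. The set of $F\in G$ for which $\rho_s(F)$ and $\rho_t(F)$ are $\Delta$-conjugate contains a Frobenius element of each $v\in T$. It is also stable under conjugation in $G$, because $\rho_s$ and $\rho_t$ agree modulo inner automorphisms. So it meets every coset of $N$, and $s$ and $t$ are conjugate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{s1:cor:finiteness}]
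Take $T$ as above, so that $T$ is nonempty and disjoint from $S$. A section which is geometric at $v\in T$ has at most $\#X(\kappa(v))$ possible classes at $v$. Hence (1) follows from Theorem~\ref{s1:thm:finite_set}.

Suppose that $x,y\in X(K)$ have the same reduction at all places of $T$. Then their pro-$\ell$ sections are conjugate. Passing to $H$, we see that the Kummer class of $z=[x-y]\in J(K)$ in $H^1(G_K,H)$ vanishes, so $z\in\ell^nJ(K)$ for all $n$. For a place $v\mid\ell$ the group $J(K_v)$ has a subgroup of finite index which is a finite free $\Z_\ell$-module. Therefore $z$ is a torsion point. A place of $T$ is odd, unramified over $\Q$ and of good reduction, so reduction at it is injective on torsion points \cite[Appendix]{katz}. Thus $z=0$ and $x=y$.
\end{proof}

\begin{remark}
Theorem~\ref{s1:thm:finite_set} has no abelian analogue. If $J(K)$ has positive rank and $T$ is a finite set disjoint from $S$, then the points of $J(K)$ which reduce to zero on $T$ give infinitely many classes in $H^1(G_K,H)$ that are trivial on $T$. Hence the theorem cannot be reached by an induction starting from the abelian quotient, which is the method of \cite{por1}.
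\end{remark}

\begin{remark}
The $p$-adic section conjecture, whose proof was announced in \cite{openai}, states that every section of the full fundamental group of a smooth proper curve of genus at least two over a finite extension of $\Q_p$ comes from a rational point. Granting it, Corollary~\ref{s1:cor:finiteness} shows that all the sections of $\pi_1(X)\to G_K$ together induce only finitely many classes of pro-$\ell$ sections. We do not use this conjecture elsewhere.
\end{remark}

Finiteness also produces curves with rational points on which the pro-$\ell$ section conjecture holds once local conditions are imposed.

\begin{corollary}
Suppose that $X$ is $\ell$-general and let $x\in X(K)$. Then there is a geometrically connected finite \'etale cover $Y\to X$ of $\ell$-power degree, with a $K$-rational point over $x$, such that every locally geometric pro-$\ell$ section of $Y$ comes from a point of $Y(K)$.
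\end{corollary}
\begin{proof}
By compactness, two sections which are conjugate modulo every open characteristic subgroup of $\Delta$ are conjugate. So by Corollary~\ref{s1:cor:finiteness} there is such a subgroup $\Delta'$ modulo which the classes of locally geometric sections remain distinct. Let $s_x$ be a section defined by $x$, and let $Y$ correspond to the open subgroup $\Delta's_x(G_K)$ of $\Pi$. This subgroup is the geometrically pro-$\ell$ fundamental group of $Y$, and $Y$ has a rational point over $x$.

A locally geometric section $t$ of $Y$ is also a locally geometric section of $X$, and it agrees with $s_x$ modulo $\Delta'$. Hence $t=\delta s_x\delta^{-1}$ for some $\delta\in\Delta$. The coset $\delta^{-1}\Delta's_x(G_K)$ is then fixed by $s_x(G_K)$. It defines a rational point of $Y$ over $x$, and this point induces $t$.
\end{proof}

Without the condition on the Ceresa class we obtain the following statement, which applies also to hyperelliptic curves.

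\begin{theorem}\label{s6:thm:pointed}
Suppose that $g\ge4$ and that $X$ satisfies condition (1) of Definition~\ref{s1:def:general}. Call a pro-$\ell$ section $s$ exceptional if $\rho_s(G_K)$ is not rich.
\begin{enumerate}
\item If $s$ is not exceptional, then there is a finite set of places $T_s$ such that every pro-$\ell$ section conjugate to $s$ at all $v\in T_s$ is conjugate to $s$.
\item The abelianizations of any two exceptional sections differ by a torsion class in $H^1(G_K,H)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is proved in the same way as Theorem~\ref{s1:thm:finite_set}, using Proposition~\ref{s5:prop:rigidity} with $\rho=\rho_1=\rho_s$.

For (2), let $c$ be the cocycle by which two exceptional sections differ, and let $f\in G_K$ act trivially on $H$. Both sections make $f$ act trivially on $\Delta/C^3$, so $c(f)$ is central in $\Delta/C^3$. Since $L(\Z_\ell)$ has no nonzero central element of length one, $c(f)$ has trivial image in $H$. Hence the class of $c$ in $H^1(G_K,H)$ is inflated from the image $Q$ of $G_K$ in $\GL(H)$. The multiplier of $Q$ is the cyclotomic character, so $Q$ is open in the group of symplectic similitudes. It therefore contains a scalar $\lambda\ne1$, and $\lambda-1$ annihilates $H^1(Q,H)$.
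\end{proof}

Finally we check that most curves are $\ell$-general.

\begin{proposition}\label{s6:prop:generic}
Let $B$ be a smooth geometrically connected variety over $K$, and let $\mathcal X\to B$ be a family of smooth projective curves of genus $g\ge4$ whose classifying map $B\to\mathcal M_g$ is dominant. Then the set of $b\in B(K)$ for which $\mathcal X_b$ is not $\ell$-general is thin. Moreover, the closed points $b$ for which $\mathcal X_b$ is $\ell$-general over its residue field are Zariski dense in $B$.
\end{proposition}
\begin{proof}
Let $Q$ be the image of $\pi_1(B)$ in $\Out(\Delta/C^3)$. By dominance, the topological fundamental group of $B(\mathbb C)$ maps onto a subgroup of finite index of the mapping class group. The mapping class group surjects onto $\Symp_{2g}(\Z)$. By Johnson's theorem \cite{johnson}, the kernel of this surjection has infinite image in $\Out(\Delta/C^3)$. So the image of $Q$ in $\GL(H)$ contains an open subgroup of $\Symp(H)$, and the kernel of $Q\to\GL(H)$ is infinite. A fibre is therefore $\ell$-general as soon as the Galois group of its residue field surjects onto $Q$.

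The group $Q$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Thus the Galois group surjects onto $Q$ whenever a certain connected finite \'etale cover of $B$ has connected fibre over $b$, see \cite[\S10.6]{serre}. This holds for all $b\in B(K)$ outside a thin set. For the last statement, compose the cover with a generically finite rational map from $B$ to an affine space and apply Hilbert's irreducibility theorem.
\end{proof}

Thin subsets of an affine space have density zero among integral points \cite[Ch.~13]{serre}. For example, order the intersections of a quadric and a cubic in $\mathbb P^3_\Q$ by the size of their integer coefficients. Then, for each fixed $\ell$, Theorem~\ref{s1:thm:finite_set} and Corollary~\ref{s1:cor:finiteness} apply to a set of these curves of density one. Since Definition~\ref{s1:def:general} is stable under finite extensions of the base field, they apply to each such curve over every number field.

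\end{document}
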